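\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round,authoryear]{natbib}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\IR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\hQ}{\widehat Q}
\newcommand{\tth}{\tilde\theta}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}{|\mspace{-1mu}|\mspace{-1mu}|}
\newcommand{\jump}[1]{[\![#1]\!]}

\title{Linear Sobolev Extension from Arbitrary Closed Sets and\\
A Posteriori Error Estimates with Boundary Correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
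\maketitle

\begin{abstract}
An a posteriori estimate for an unfitted finite element method can account for
the geometry through a boundary correction, that is, a lifting of the misfit in
the Dirichlet data. It is sharp only if the lifting has nearly minimal energy.
We construct such a lifting for every geometry. For any closed set
$\Gamma\subset\IR^d$ and any $1<p<\infty$, two sweeps through the dyadic tree of
$\Gamma$ define a linear extension operator on the traces of $W^{1,p}(\IR^d)$,
with a norm bounded in terms of $d$ and $p$ alone. This solves the linear
extension problem for $W^{1,p}$ in the range $1<p\le d$. It yields a reliable
and efficient error estimator on every bounded open set, with constants that do
not depend on the set. On a grid the sweeps have linear cost and also give an
optimal preconditioner for an arbitrary set of Dirichlet nodes.
\end{abstract}

\section{Introduction}

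Unfitted finite element methods, such as the cut finite element method of
\citet{BH12}, are intended for geometries that are too intricate to mesh. Their
analysis nevertheless assumes, as a rule, a regular boundary that the mesh
resolves. Small holes, thin wires, cracks and rough walls are excluded, or they
enter the constants. These are also the cases in which it is hardest to tell,
without an error estimator, whether the geometry has been approximated well
enough.

\citet*{BHL22} derived a residual estimator for the cut finite element method
that includes the geometry error. They collect this error in one term
$\|\nabla\tilde e\|$, where the boundary correction $\tilde e$ is any $H^1$
function that equals the misfit $g-u_h$ on the true boundary. They note that a
poor choice of $\tilde e$ overestimates the error, and they propose a choice for
piecewise smooth planar domains. For fitted meshes on curved domains see
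\citet{DR98}, and for inexact boundary conditions see \citet{RSS03}. Further
estimators for unfitted methods are due to \citet{CH21} and \citet{CLX21}, and
recent a priori bounds on approximate domains to \citet{LLM26}. Unresolved
details with Neumann conditions were studied by \citet{CS04} and \citet{BCV22}.
All of these works place regularity assumptions on the geometry.

Choosing $\tilde e$ well for every geometry is an instance of the extension
problem that goes back to \citet{Wh34}. Given a closed set $\Gamma\subset\IR^d$,
one asks for the size of the least $W^{1,p}(\IR^d)$ norm of an extension of a
function on $\Gamma$, and for a linear operator that attains it up to a
constant. For $p>d$ this was done for all closed sets by \citet{Sh09}, and for
higher derivatives by \citet{FIL14}. The energy norm belongs to the other range
$p\le d$, in which points have no capacity. There the problem has been solved
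for sets that are uniformly thick at all scales \citep{JW84,Ry00,VT20}. For
arbitrary compact sets \citet{Ty21} obtained a description with an arbitrarily
small loss in the exponent $p$. To our knowledge the sharp problem has remained
open. For $p=2$ the minimal extension is linear, but finding it means solving a
Dirichlet problem on the exact geometry.

In this paper we give an explicit linear extension operator $E$ such that
\[
\|Ew\|_{W^{1,p}(\IR^d)}\le C(d,p)\,
\inf\big\{\|W\|_{W^{1,p}(\IR^d)} : W|_\Gamma=w\big\}
\]
for every closed set $\Gamma$ and every $1<p<\infty$
(Theorem~\ref{thm:ext}). It consists of one averaging sweep and one relaxation
sweep over the dyadic cubes that meet $\Gamma$, and no equation is solved. We
use it twice in the error estimator: $E$ supplies the boundary correction, and
the projection $I-E$ supplies test functions that measure the residual near the
boundary. The estimator is reliable and efficient on every bounded open set, and
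its constants do not depend on the set. The same projection turns the
preconditioner of \citet{BPX90} into one that is optimal for every set of
Dirichlet nodes, without geometric conditions such as those of \citet{KY94}.

The difficulty is that the capacity of $\Gamma$ may vary arbitrarily with
position and scale, and the data should influence the extension only in
proportion to it. We measure this proportion by the series and parallel laws on
the dyadic tree. The description of capacity by trees is well known
\citep{HW83,BP92,ARSW14}. Extensions built by successive corrections from coarse
to fine scales were used by \citet{Ty21} and, on regular interfaces, by
\citet{HLMN94}. \citet{FK23} obtained linear extension operators on radially
symmetric trees from random walks and Hardy inequalities. Our proof rests on two
Hardy inequalities that need no symmetry, and on a packing property of the cubes
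of small relative capacity, which allows us to pass from the tree to $\IR^d$
without a loss in $p$.

Section~\ref{sec:2} contains the model problem, the operator $E$ and the
inequalities on the tree. The extension theorem is proved in
Section~\ref{sec:3}, reliability in Section~\ref{sec:4} and efficiency in
Section~\ref{sec:5}. Section~\ref{sec:6} treats the finite version of the
construction and gives examples.

\section{Model Problem and the Extension Operator}\label{sec:2}

We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ if also $b\lesssim a$. In
statements about the extension operator, $C$ depends only on $d$ and $p$. In the
error estimates it depends only on $d$, the polynomial degree, the shape
regularity of the mesh and the constant $C_0$ in \eqref{eq:galerkin}. It never
depends on $\Omega$ or $\Gamma$. The $L^2(D)$ norm is $\|\cdot\|_D$, and the
norms of $L^p(\IR^d)$ and $W^{1,p}(\IR^d)$ are $\|\cdot\|_p$ and
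$\|\cdot\|_{1,p}$.

\subsection{The Continuous Problem and the Discrete Solution}

Let $\Omega\subset\IR^d$, $d\ge2$, be any nonempty bounded open set, scaled so
that $\Omega\subset(0,1)^d$, and let $\rho$ be the distance to $\partial\Omega$.
For $f\in L^2(\Omega)$ and $g\in H^1(\IR^d)$ let $u$ be the weak solution of
\begin{equation}\label{eq:poisson}
-\Delta u=f\quad\text{in }\Omega,\qquad u-g\in H^1_0(\Omega).
\end{equation}

Let $\cT_h$ be a conforming, shape regular simplicial mesh of a polyhedron that
contains $\overline\Omega$. For $K\in\cT_h$ let $h_K$ be its diameter and
$\triangle_K$ the union of the elements that meet it. Let $u_h$ be a continuous
piecewise polynomial of degree $k$ on $\cT_h$, continued to $\IR^d$ as a
Lipschitz function with compact support. We put $e=u-u_h$ and
\[
\cR(v)=(f,v)_\Omega-(\nabla u_h,\nabla v)_\Omega ,
\]
so that $\cR(v)=(\nabla e,\nabla v)_\Omega$ for $v\in H_0^1(\Omega)$. For a
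vertex $x$ let $\lambda_x$ be the piecewise linear hat function and $h_x$ the
diameter of its support. Our only assumption on $u_h$ is that, for some
$C_0\ge2$,
\begin{equation}\label{eq:galerkin}
\cR(\lambda_x)=0\qquad\text{for all vertices $x\in\Omega$ with }
\rho(x)\ge C_0h_x .
\end{equation}
This holds for the cut finite element solution of \citet{BHL22}, with zero
values at inactive nodes, if the computational domain differs from $\Omega$ only
within distance $O(h_K)$ of $\partial\Omega$ on each element $K$. Indeed, for
$C_0$ large the Nitsche and ghost penalty terms vanish on these $\lambda_x$.

\subsection{Traces on Closed Sets}

Let $1<p<\infty$ and let $\Gamma\subset\IR^d$ be closed and nonempty. We
identify $W\in W^{1,p}(\IR^d)$ with its quasicontinuous representative. The
trace $w=W|_\Gamma$ is then defined up to sets of $(1,p)$-capacity zero, and we
set
\[
\|w\|_{\Gamma,p}=\inf\{\|W\|_{1,p}: W|_\Gamma=w\}.
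\]
We use two standard facts, for which we refer to \citet{AH96}.
\begin{itemize}
\item[(F1)] $W|_\Gamma=0$ if and only if $W$ belongs to
$W_0^{1,p}(\IR^d\setminus\Gamma)$, the closure of
$C_c^\infty(\IR^d\setminus\Gamma)$ in $W^{1,p}(\IR^d)$.
\item[(F2)] If a finite positive measure $\nu$ satisfies
$|\int W\,d\nu|\le C\|W\|_{1,p}$ for $W\in C_c^\infty(\IR^d)$, then $\nu$
vanishes on sets of capacity zero, every $W\in W^{1,p}(\IR^d)$ is
$\nu$-integrable, and the inequality holds for all such $W$.
\end{itemize}

\subsection{The Extension Operator}\label{sec:E}

For $j\ge0$ let $\cD_j$ be the set of closed dyadic cubes of side $2^{-j}$,
which we call cubes of level $j$. Cubes of level $0$ are \emph{roots}. A cube
$Q$ has side $\ell_Q$ and, unless it is a root, a parent $\hQ$. We write $3Q$
and $5Q$ for its concentric dilates, and $W_Q$ for the mean of $W$ over $Q$.
Note that $5Q\subset3\hQ$. Let $V_j$ be the space of continuous functions that
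are multilinear on each cube of $\cD_j$, with nodal basis $\varphi_{j,z}$.

We begin with a finite algorithm. Its input is a level $n\ge1$, a set of cubes
$L\in\cD_n$, called \emph{leaves}, and a number $a_L$ for each leaf. A cube is
\emph{active} if it contains a leaf, and $\cA_j$ is the set of active cubes of
level $j$.

\medskip\noindent\emph{Upward sweep.} Put $\theta_L=1$ on the leaves. For every
other active cube $Q$, with sums over its active children $Q'$, put
\begin{equation}\label{eq:up}
\sigma_Q=\Big(2^{p-d}\sum_{Q'}\theta_{Q'}^{p-1}\Big)^{1/(p-1)},\qquad
\theta_Q=\frac{\sigma_Q}{1+\sigma_Q},\qquad
a_Q=\frac{\sum_{Q'}\theta_{Q'}^{p-1}a_{Q'}}{\sum_{Q'}\theta_{Q'}^{p-1}} .
\end{equation}

\noindent\emph{Downward sweep.} Put $v_{-1}=0$. For $j=0,\dots,n$ define
$v_j\in V_j$ by the nodal values
\begin{equation}\label{eq:down}
v_j(z)=v_{j-1}(z)+
\frac{\sum_Q\theta_Q\,\big(a_Q-v_{j-1}(z)\big)}
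{\max\big\{\tfrac13,\ \sum_Q\theta_Q\big\}},
\end{equation}
where both sums run over the cubes $Q\in\cA_j$ with $z\in3Q$.

\medskip
Thus $v_j(z)$ is a convex combination of $v_{j-1}(z)$ and the nearby $a_Q$. If
$z\in3Q$, then $a_Q$ has weight at most $3\theta_Q$ and $v_{j-1}(z)$ has weight
at most $(1-3\theta_Q)_+$. Let
\[
U_j=\bigcup_{Q\in\cA_j}3Q .
\]
The increment $v_j-v_{j-1}$ is supported in the cubes $5Q$, $Q\in\cA_j$, and
these lie in $U_{j-1}$. Hence
\begin{equation}\label{eq:frozen}
v_i=v_j\quad\text{outside }U_j,\qquad i\ge j .
\end{equation}

Now let $\Gamma$ be closed, and take as leaves the cubes of $\cD_n$ that meet
$\Gamma$. The active cubes are those that meet $\Gamma$, and the closed sets
$U_j$ decrease to $\Gamma$. The recursion for $\theta$ is monotone and takes
values in $[0,1]$. The numbers $\theta_Q^n$ obtained with leaves of level $n$
therefore decrease, as $n\to\infty$, to limits $\theta_Q\ge0$ that satisfy the
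same recursion. If $\theta_Q>0$, start at $Q$ and pass repeatedly to a child
$Q'$, chosen with probability proportional to $\theta_{Q'}^{p-1}$. These cubes
shrink to a random point of $\Gamma\cap Q$, whose law we call $\nu_Q$. For a
function $w$ on $\Gamma$ put $a_Q=\int w\,d\nu_Q$, run \eqref{eq:down} for all
$j\ge0$, omitting the cubes with $\theta_Q=0$, and define
\begin{equation}\label{eq:E}
Ew=w\quad\text{on }\Gamma,\qquad Ew=v_j\quad\text{outside }U_j .
\end{equation}
This is consistent by \eqref{eq:frozen}, and $E$ is linear.

\subsection{Some Inequalities on the Tree}

In this subsection we consider the finite algorithm, and all sums and products
run over active cubes. Since $\sigma_Q\le2^{p/(p-1)}$,
\begin{equation}\label{eq:theta}
1-\theta_{\hQ}\gtrsim1,\qquad \theta_Q\lesssim\theta_{\hQ}.
\end{equation}
For $Q\subseteq R$ define
\[
c_Q=\ell_Q^{d-p}\theta_Q^{p-1},\qquad
\pi(Q,R)=\prod_{Q\subsetneq R'\subseteq R}(1-\theta_{R'}).
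\]
Let $\mu_R(Q)$ be the probability that the random descent from $R$, with the
weights in \eqref{eq:up}, visits $Q$. Then $a_R=\sum_L\mu_R(L)a_L$. The relation
$\theta_R=\sigma_R(1-\theta_R)$ says that $c_R$ is $(1-\theta_R)^{p-1}$ times
the sum of $c$ over the children of $R$. Multiplying the transition
probabilities, we get
\begin{equation}\label{eq:mu}
\mu_R(Q)=\frac{c_Q}{c_R}\,\pi(Q,R)^{p-1}.
\end{equation}
Let $\kappa\in(0,1)$ be given by $\kappa^{p-1}=3/4$, let $i(Q,R)$ be the
difference of the levels of $Q$ and $R$, and put
\[
\tth_Q=\sum_{R\supseteq Q}\kappa^{i(Q,R)/2}\,\theta_R\ \ge\ \theta_Q .
\]
For numbers $\delta_Q\ge0$ we write
\[
\|\delta\|^p=\sum_Q\ell_Q^{d-p}\delta_Q^p,\qquad
A_Q(\delta)=\sum_{R\subseteq Q}\mu_Q(R)\,\delta_R,\qquad
B_Q(\delta)=\sum_{R\supseteq Q}\pi(Q,R)\,\delta_R .
\]

\begin{lem}\label{lem:hardy}
For all such $\delta$,
\[
\sum_Q\tth_Q\,c_Q\,\big(A_Q(\delta)^p+B_Q(\delta)^p\big)\lesssim\|\delta\|^p .
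\]
\end{lem}

\begin{proof}
We first show that for $\gamma>0$ and $Q_0\subseteq Q_1$
\begin{equation}\label{eq:chain}
\sum_{Q_0\subseteq R\subseteq Q_1}\tth_R\,
\big(\pi(Q_0,R)^\gamma+\pi(R,Q_1)^\gamma\big)\le C(p,\gamma).
\end{equation}
If $I$ is a set of consecutive cubes of this chain, then
$\sum_I\tth_R\lesssim1+\sum_I\theta_R$, by summing geometric series and using
$\theta\le1$ for the cubes above $I$. Let $s(R)$ be the sum of $\theta$ from
$Q_0$ to $R$, both included. Then $\pi(Q_0,R)\le\exp(1-s(R))$. For each integer
$i\ge0$ the cubes with $i\le s(R)<i+1$ are consecutive, and their $\theta_R$ add
up to at most $2$. They contribute at most $C\exp(-\gamma i)$ to the first part
of the sum. The second part is treated in the same way, starting from $Q_1$.
This proves \eqref{eq:chain}. Taking a leaf for $Q_0$ and averaging with the
weights $\mu_{Q_1}(Q_0)$, we also obtain
\begin{equation}\label{eq:chain2}
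\sum_{R\subseteq Q_1}\mu_{Q_1}(R)\,\tth_R\,\pi(R,Q_1)^\gamma\le C(p,\gamma).
\end{equation}

Apply H\"older's inequality to $A_Q$ with the weights
$\mu_Q(R)\theta_R\pi(R,Q)^{1/2}$, whose sum is bounded by \eqref{eq:chain2}.
With \eqref{eq:mu} this gives
\[
c_QA_Q^p\lesssim
c_Q\sum_{R\subseteq Q}\mu_Q(R)\,\theta_R^{1-p}\,\pi(R,Q)^{(1-p)/2}\,\delta_R^p
=\sum_{R\subseteq Q}\pi(R,Q)^{(p-1)/2}\,\ell_R^{d-p}\delta_R^p .
\]
Multiply by $\tth_Q$ and sum over $Q\supseteq R$ first. By \eqref{eq:chain} the
result is at most $C\|\delta\|^p$.

Apply H\"older's inequality to $B_Q$ with the weights $\theta_R\pi(Q,R)^{1/p}$,
whose sum is bounded by \eqref{eq:chain}. With \eqref{eq:mu} this gives
\[
c_QB_Q^p\lesssim
c_Q\sum_{R\supseteq Q}\theta_R^{1-p}\,\pi(Q,R)^{p-1+1/p}\,\delta_R^p
=\sum_{R\supseteq Q}\mu_R(Q)\,\pi(Q,R)^{1/p}\,\ell_R^{d-p}\delta_R^p .
\]
Multiply by $\tth_Q$, sum over $Q\subseteq R$ first, and use \eqref{eq:chain2}.
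\end{proof}

Call an active cube \emph{thick} if $\theta_Q\ge1/3$, and \emph{thin} otherwise.
Leaves are thick. On a thick cube the downward sweep discards all earlier
values. The corrections made on thin cubes accumulate, and the next lemma
controls their overlap. We denote by $M$ the uncentered maximal operator over
axis-parallel cubes.

\begin{lem}\label{lem:thin}
There are weights $\omega_Q\in(0,1]$ on the thin cubes such that $\omega_Q=1$
if $Q$ has no thin parent, $\omega_Q^{1-p}\theta_Q\le\tth_Q$, and
\begin{align}
\sum_{Q\ \mathrm{thin}}\omega_Q|Q|\inf_QH&\lesssim\int_{\IR^d}H ,
\label{eq:carleson}\\
\Big\|\sum_{Q\ \mathrm{thin}}\xi_Q\one_{3Q}\Big\|_p^p
&\lesssim\sum_{Q\ \mathrm{thin}}\omega_Q^{1-p}\,\xi_Q^p\,|Q|
\label{eq:overlap}
\end{align}
for all measurable $H\ge0$ and all numbers $\xi_Q\ge0$.
\end{lem}

\begin{proof}
We group the thin cubes into clusters, from coarse to fine levels. A thin cube
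$Q$ joins the cluster of its parent if the parent is thin and
$\theta_Q\le\kappa^{i(Q,T)}\theta_T$, where $T$ is the largest cube, or
\emph{top}, of that cluster. Otherwise $Q$ is the top of a new cluster. For $Q$
in the cluster of $T$ define $\omega_Q$ by $\omega_Q^{p-1}=\kappa^{i(Q,T)/2}$.
Then $\omega_T=1$ and
$\omega_Q^{1-p}\theta_Q\le\kappa^{i(Q,T)/2}\theta_T\le\tth_Q$.

If $Q$ is thin, then $\sigma_Q\le\frac32\theta_Q$, so its children satisfy
\[
\sum_{Q'}|Q'|\,\theta_{Q'}^{p-1}=2^{-p}|Q|\,\sigma_Q^{p-1}
\le\tfrac12|Q|\,\theta_Q^{p-1}.
\]
Fix a top $T$ and put $X(Q)=(4/3)^{i(Q,T)}|Q|\,(\theta_Q/\theta_T)^{p-1}$. We
have just seen that $\sum_{Q'}X(Q')\le\frac23X(Q)$ for every $Q$ in the cluster.
Call an active cube an \emph{exit} if its parent is in the cluster and the cube
itself is not. An exit $Q$, thick or thin, has
$\theta_Q>\kappa^{i(Q,T)}\theta_T$, that is, $X(Q)>|Q|$. Induction from fine to
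coarse levels gives
\[
\sum_{Q\ \mathrm{exit}}|Q|\le\sum_{Q\ \mathrm{exit}}X(Q)
\le\tfrac23X(T)=\tfrac23|T| .
\]
Every top strictly inside $T$ lies in an exit. The parts of the tops that are
not covered by their exits are therefore disjoint up to null sets, and
$\sum_{T\subseteq R}|T|\le3|R|$ for every dyadic cube $R$.

A thin cube in $R$ belongs either to a cluster with top in $R$ or to the cluster
of $R$. Within a cluster, $\omega$ decreases geometrically with the level. Hence
\[
\sum_{Q\subseteq R,\ Q\ \mathrm{thin}}\omega_Q|Q|
\lesssim|R|+\sum_{T\subseteq R}|T|\lesssim|R| .
\]
Apply this to the maximal cubes $R$ with $\inf_RH>t$ and integrate over $t>0$ to
get \eqref{eq:carleson}. Finally, let $H\ge0$ and $p'=p/(p-1)$. Then
\[
\sum_Q\xi_Q\int_{3Q}H\lesssim\sum_Q\xi_Q|Q|\inf_QMH
\le\Big(\sum_Q\omega_Q^{1-p}\xi_Q^p|Q|\Big)^{1/p}
\Big(\sum_Q\omega_Q|Q|\inf_Q(MH)^{p'}\Big)^{1/p'} .
\]
The last factor is at most $C\|H\|_{p'}$ by \eqref{eq:carleson} and the maximal
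theorem, and \eqref{eq:overlap} follows by duality.
\end{proof}

\section{Quasi-Optimality of the Extension}\label{sec:3}

\begin{thm}\label{thm:ext}
Let $1<p<\infty$ and let $\Gamma\subset\IR^d$ be any nonempty closed set. For
every trace $w$ of a function in $W^{1,p}(\IR^d)$, the function $Ew$ in
\eqref{eq:E} is well defined, belongs to $W^{1,p}(\IR^d)$, has trace $w$, and
satisfies
\begin{equation}\label{eq:main}
\|w\|_{\Gamma,p}\le\|Ew\|_{1,p}\le C\,\|w\|_{\Gamma,p},
\end{equation}
where $C$ depends only on $d$ and $p$. The map $W\mapsto W-E(W|_\Gamma)$ is a
projection of $W^{1,p}(\IR^d)$ onto $W_0^{1,p}(\IR^d\setminus\Gamma)$ of norm at
most $1+C$.
\end{thm}

\begin{proof}
We write $EW$ for $E(W|_\Gamma)$. Let first $W\in C_c^\infty(\IR^d)$. Run the
finite algorithm with the cubes of $\cD_n$ that meet $\Gamma$ as leaves and with
$a_L=W_L$. Mark its quantities by a superscript $n$, and put $E_nW=v_n^n$.
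Lemma~\ref{lem:finite} below shows that
\begin{equation}\label{eq:uniform}
\|E_nW\|_{1,p}\lesssim\|W\|_{1,p},\qquad
\theta_Q^n|a_Q^n|\lesssim|Q|^{-1/p}\|W\|_{1,p}.
\end{equation}

If $\theta_Q>0$, then by \eqref{eq:mu} the probabilities $\mu_Q^n(R)$ converge
to the probabilities $\mu_Q(R)$ of the descent that defines $\nu_Q$. For each
fixed level $i$, the numbers $a_Q^n$ and $\int W\,d\nu_Q$ differ by at most
$C2^{-i}\|\nabla W\|_\infty$ from $\sum_{R\in\cA_i}\mu_Q^n(R)W_R$ and
$\sum_{R\in\cA_i}\mu_Q(R)W_R$, respectively. Hence $a_Q^n\to\int W\,d\nu_Q$. If
$\theta_Q=0$, then $\theta_Q^na_Q^n\to0$ because $W$ is bounded. It follows that
$v_j^n\to v_j$ for each $j$, and by \eqref{eq:frozen} that $E_nW\to EW$
pointwise outside $\Gamma$. At the nodes in $U_n$ the function $E_nW$ is an
average of nearby leaf values, so
\[
|W-E_nW|\le\varepsilon_n:=C2^{-n}\|\nabla W\|_\infty\qquad\text{on }U_n .
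\]
Thus $E_nW\to EW$ everywhere, and \eqref{eq:uniform} gives
$\|EW\|_{1,p}\lesssim\|W\|_{1,p}$. The functions
\[
\operatorname{sign}(W-E_nW)\,\big(|W-E_nW|-\varepsilon_n\big)_+
\]
are Lipschitz, have compact support in $\IR^d\setminus\Gamma$, are bounded in
$W^{1,p}(\IR^d)$, and converge pointwise to $W-EW$. They therefore converge
weakly, and
\begin{equation}\label{eq:W0}
W-EW\in W_0^{1,p}(\IR^d\setminus\Gamma).
\end{equation}

Now let $W\in W^{1,p}(\IR^d)$ and choose $W_i\in C_c^\infty(\IR^d)$ with
$W_i\to W$. Then $EW_i$ converges in $W^{1,p}(\IR^d)$ to a function $Z$ with
$\|Z\|_{1,p}\lesssim\|W\|_{1,p}$. By \eqref{eq:W0} and (F1),
$Z|_\Gamma=W|_\Gamma$. By the second bound in \eqref{eq:uniform} and (F2), the
integrals $\int W\,d\nu_Q$ exist, depend only on $W|_\Gamma$, and are the limits
of $\int W_i\,d\nu_Q$. Near a point outside $\Gamma$, formula \eqref{eq:E}
involves only finitely many of them, so $Z=EW$ there as well. Taking the infimum
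over all $W$ with trace $w$ gives \eqref{eq:main}. The last assertion follows
from (F1).
\end{proof}

\begin{rem}
With $U_{-1}=\IR^d$, the theorem expresses the trace norm as
\[
\|w\|_{\Gamma,p}^p\simeq\int_\Gamma\big(|w|^p+|\nabla w|^p\big)\,dx
+\sum_{j\ge0}\int_{U_{j-1}\setminus U_j}\big(|v_j|^p+|\nabla v_j|^p\big)\,dx .
\]
Here $\nabla w$ is the approximate gradient, and the first term is absent if
$|\Gamma|=0$. The theorem also shows that $W_0^{1,p}(D)$ is complemented in
$W^{1,p}(\IR^d)$, uniformly over all open sets $D$.
\end{rem}

\begin{lem}\label{lem:finite}
Consider the finite algorithm with any set of leaves, and let
$W\in W^{1,p}(\IR^d)$. Suppose that $a_L=W_L$ for all leaves, or that
$W\in V_n$ and each $a_L$ is the value of $W$ at a vertex of $L$. Then
\[
\|v_n\|_{1,p}\lesssim\|W\|_{1,p},\qquad
\theta_Q|a_Q|\lesssim|Q|^{-1/p}\|W\|_{1,p}\quad\text{for all active }Q .
\]
\end{lem}

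\begin{proof}
We may assume $W\ne0$. Let $G=|W|+|\nabla W|$. Let $\Lambda_Q$ be the supremum
of the means of $G$ over all axis-parallel cubes containing $Q$, rounded up to
an integer power of $2$. Then $\Lambda_{\hQ}\le\Lambda_Q$,
$|W_Q|\le\Lambda_Q\le2|Q|^{-1/p}\|G\|_p$, and $\Lambda_Q\lesssim MG$ on $5Q$. If
$\ell_R\simeq\ell_Q$ and $\operatorname{dist}(Q,R)\lesssim\ell_Q$, then
\begin{equation}\label{eq:poincare}
\Lambda_R\simeq\Lambda_Q,\qquad |W_R-W_Q|\lesssim\ell_Q\Lambda_Q ,
\end{equation}
the second bound by Poincar\'e's inequality. In both cases of the lemma,
$|a_L-W_L|\lesssim\ell_L\Lambda_L$.

\smallskip\noindent\emph{Step 1: a summable sequence.}
For an active cube $Q$ put $\delta_Q=\ell_Q\Lambda_Q$ if $Q$ is a root, or
$\Lambda_Q>\Lambda_{\hQ}$, or $Q$ is thin with a thick parent. Put $\delta_Q=0$
otherwise. Then, unless $Q$ is a root,
\begin{equation}\label{eq:halving}
\ell_Q\Lambda_Q\le\tfrac12\ell_{\hQ}\Lambda_{\hQ}+\delta_Q .
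\end{equation}
The cubes of the first two kinds with a given value $\Lambda_Q=2^i$ do not
overlap, and they lie in $\{MG>2^{i-1}\}$. The cubes of the third kind have
$\omega_Q=1$, so \eqref{eq:carleson} applies to them with $H=(MG)^p$. Therefore
\begin{equation}\label{eq:delta}
\|\delta\|^p=\sum_{\delta_Q\ne0}|Q|\Lambda_Q^p
\lesssim\sum_{i\in\mathbb Z}2^{ip}\,|\{MG>2^{i-1}\}|+\|MG\|_p^p
\lesssim\|W\|_{1,p}^p .
\end{equation}

\smallskip\noindent\emph{Step 2: the upward sweep.}
For a leaf $L\subseteq Q$, \eqref{eq:poincare} and \eqref{eq:halving} give
\[
|a_L-W_Q|\lesssim\sum_{L\subseteq R\subseteq Q}\ell_R\Lambda_R
\lesssim\ell_Q\Lambda_Q+\sum_{L\subseteq R\subseteq Q}\delta_R .
\]
Averaging with the weights $\mu_Q(L)$ and writing $A_Q=A_Q(\delta)$, we obtain
\begin{equation}\label{eq:aQ}
|a_Q-W_Q|\lesssim\ell_Q\Lambda_Q+A_Q .
\end{equation}
By Lemma~\ref{lem:hardy} and \eqref{eq:delta},
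\[
\sum_Q\ell_Q^{d-p}(\theta_QA_Q)^p=\sum_Q\theta_Qc_QA_Q^p\lesssim\|W\|_{1,p}^p .
\]
Together with \eqref{eq:aQ} and $\ell_Q\le1$, this proves the second assertion.
Let $b_Q$ be the sum of $\theta_RA_R$ over the active cubes $R$ of the same
level as $Q$ with $3R\cap3Q\ne\emptyset$. The last display also shows that
$\|b\|\lesssim\|W\|_{1,p}$. Put $B_Q=B_Q(\delta+b)$. Lemma~\ref{lem:hardy}
yields
\begin{equation}\label{eq:AB}
\sum_Q\tth_Qc_Q(A_Q+B_Q)^p\lesssim\|W\|_{1,p}^p .
\end{equation}
From the definition,
\begin{equation}\label{eq:Brec}
B_Q=\delta_Q+b_Q+(1-\theta_{\hQ})B_{\hQ},
\end{equation}
so $B_{\hQ}\lesssim B_Q$ by \eqref{eq:theta}. Here and below, terms with $\hQ$
are zero if $Q$ is a root.

\smallskip\noindent\emph{Step 3: the downward sweep.}
For $Q\in\cA_j$ let $D_Q=\max_{3Q}|v_j-W_Q|$. The maximum is attained at a node.
We use the bounds for the weights in \eqref{eq:down}, the inclusion
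$3Q\subset3\hQ$, \eqref{eq:poincare} and \eqref{eq:aQ}, and for a root the bound
$|W_Q|\le\ell_Q\Lambda_Q$. They give
\begin{equation}\label{eq:Drec}
D_Q\le(1-3\theta_Q)_+D_{\hQ}+C_1(\ell_Q\Lambda_Q+b_Q).
\end{equation}
We claim that
\begin{equation}\label{eq:D}
D_Q\lesssim\ell_Q\Lambda_Q+B_Q\quad\text{if $Q$ is thick},\qquad
D_Q+\ell_Q\Lambda_Q\lesssim B_Q\quad\text{if $Q$ is thin}.
\end{equation}
The first bound is immediate. For thin $Q$ put
$Y_Q=D_Q/(1-\theta_Q)+5C_1\ell_Q\Lambda_Q$. Since $1-\theta_Q\ge2/3$,
\eqref{eq:Drec} implies
\[
Y_Q\le D_{\hQ}+\tfrac{13}2C_1\ell_Q\Lambda_Q+\tfrac32C_1b_Q .
\]
If $Q$ has no thin parent, then $\ell_Q\Lambda_Q=\delta_Q$, and the first bound
in \eqref{eq:D} gives $Y_Q\lesssim\delta_Q+b_Q+B_{\hQ}\lesssim B_Q$. If $\hQ$ is
thin, then \eqref{eq:halving} and $\frac{13}4\le\frac23\cdot5$ give
\[
Y_Q\le(1-\theta_{\hQ})Y_{\hQ}+7C_1(\delta_Q+b_Q).
\]
Comparing with \eqref{eq:Brec}, we find by induction that $Y_Q\le CB_Q$, with
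one constant for all levels. This proves \eqref{eq:D}.

\smallskip\noindent\emph{Step 4: summation of the increments.}
Put $y_Q=\theta_Q(A_Q+B_Q)/\ell_Q$. For $Q\in\cA_j$ and $z\in3Q$,
\eqref{eq:poincare}, \eqref{eq:aQ} and \eqref{eq:D} show that
\[
|a_Q-v_{j-1}(z)|\lesssim\ell_Q\Lambda_Q+A_Q+D_{\hQ}
\lesssim\ell_Q\Lambda_Q+A_Q+B_Q .
\]
If $\hQ$ is thin, the term $\ell_Q\Lambda_Q$ can be dropped, because then
$\ell_Q\Lambda_Q\lesssim B_{\hQ}\lesssim B_Q$. Since $\ell_Q\le1$, we obtain
\begin{equation}\label{eq:incr}
|v_j-v_{j-1}|+|\nabla(v_j-v_{j-1})|
\lesssim\sum_{Q\in\cA_j}(y_Q+\Lambda_Q)\one_{5Q},
\end{equation}
where $\Lambda_Q$ can be dropped if $\hQ$ is thin.

Fix a point $x$ that lies on no face of the grid of level $n$. Let $J$ be the
largest level at which $x\in3Q$ for a thick cube $Q$, and let $J=-1$ if there is
none. If $J\ge0$, then for this cube
\[
|v_J(x)|+|\nabla v_J(x)|\lesssim|W_Q|+D_Q/\ell_Q\lesssim\Lambda_Q+y_Q ,
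\]
since $\theta_Q\ge1/3$. At level $J+1$ only boundedly many terms of
\eqref{eq:incr} are nonzero at $x$. If $Q$ has level at least $J+2$ and
$x\in5Q$, then $x\in3\hQ$, and $\hQ$ is thin by the choice of $J$. Hence, almost
everywhere,
\[
|v_n|+|\nabla v_n|\lesssim MG+\Big(\sum_Qy_Q^p\one_{5Q}\Big)^{1/p}
+\sum_{Q:\ \hQ\ \mathrm{thin}}y_Q\one_{3\hQ}.
\]
We take $L^p$ norms and apply \eqref{eq:overlap} to the last sum. We have
$|Q|y_Q^p=\theta_Qc_Q(A_Q+B_Q)^p$. If $\hQ$ is thin, then
$\omega_{\hQ}^{1-p}\theta_Q\lesssim\tth_{\hQ}\lesssim\tth_Q$ by \eqref{eq:theta}
and Lemma~\ref{lem:thin}. Therefore
\[
\|v_n\|_{1,p}^p\lesssim\|MG\|_p^p+\sum_Q\tth_Qc_Q(A_Q+B_Q)^p ,
\]
and the first assertion follows from \eqref{eq:AB}.
\end{proof}

\section{Global Reliability}\label{sec:4}

In this section and the next, $p=2$ and $\Gamma=\partial\Omega$. We measure the
error by
\begin{equation}\label{eq:norm}
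\tn e\tn^2=\|\nabla e\|_\Omega^2+|g-u_h|_\Gamma^2,\qquad
|w|_\Gamma=\inf\big\{\|\nabla W\|_{\IR^d}:
W\in H^1_{\rm loc}(\IR^d),\ W|_\Gamma=w\big\}.
\end{equation}
This quantity does not involve the mesh. On a Lipschitz domain $|\cdot|_\Gamma$
is equivalent to the $H^{1/2}(\partial\Omega)$ seminorm, and $\tn e\tn$ is
equivalent to $\|\nabla e\|_\Omega$, with constants that depend on the domain.
For $\|\nabla e\|_\Omega$ alone on a general set, see
Corollary~\ref{cor:iterate}.

The estimator has three parts. The first is the \emph{boundary correction}
\begin{equation}\label{eq:etilde}
\tilde e=m+E(g-u_h-m),
\end{equation}
where the number $m$ minimizes the quadratic function
$m\mapsto\|\nabla E(g-u_h)-m\nabla E1\|_{\IR^d}^2$. The second consists of the
usual residuals, with the mesh size replaced by $\tilde h=\min\{h_K,\rho\}$ on
$K$:
\begin{equation}\label{eq:etaK}
\eta_K^2=\|\tilde h\,(f+\Delta u_h)\|_{K\cap\Omega}^2
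+\|\tilde h^{1/2}\jump{\partial_nu_h}\|_{\partial K\cap\Omega}^2 ,
\end{equation}
where $\jump{\partial_nu_h}$ is the jump of the normal derivative.

For the third part let $PW=(W-EW)|_\Omega$. The restriction to $\Omega$ of a
function in $C_c^\infty(\IR^d\setminus\Gamma)$ belongs to $C_c^\infty(\Omega)$.
By Theorem~\ref{thm:ext}, $P$ therefore maps $H^1(\IR^d)$ to $H_0^1(\Omega)$
with norm at most $C(d)$, and it is the identity on $H_0^1(\Omega)$. Let $\cN$
be the set of pairs $(j,z)$ with $z\in(0,1)^d$ a node of level $j$, and let
$\cN_\Gamma$ be the set of those with $z\in U_j$. With
$\psi_{j,z}=2^{j(d-2)/2}\varphi_{j,z}$ we define
\begin{equation}\label{eq:eta}
\eta_\Gamma^2=\sum_{(j,z)\in\cN_\Gamma}\cR(P\psi_{j,z})^2,\qquad
\eta^2=\sum_{K\in\cT_h}\eta_K^2+\eta_\Gamma^2+\|\nabla\tilde e\|_{\IR^d}^2 .
\end{equation}

We shall use the multilevel norm equivalence on the unit cube
\citep{DK92,Os94}. For $\alpha\in\ell^2(\cN)$ the series
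$\sum\alpha_{j,z}\psi_{j,z}$ converges in $H_0^1((0,1)^d)$, and every $v$ in
this space satisfies
\begin{equation}\label{eq:bpx}
\|v\|_{1,2}\simeq\|\nabla v\|_{\IR^d}\simeq
\min\Big\{\|\alpha\|_{\ell^2}: v=\sum_{\cN}\alpha_{j,z}\psi_{j,z}\Big\}.
\end{equation}
If $v\in V_n$, the same holds with the sum restricted to $j\le n$.

\begin{thm}\label{thm:rel}
For every open set $\Omega\subset(0,1)^d$ and every $u_h$ satisfying
\eqref{eq:galerkin},
\begin{equation}\label{eq:rel}
\|\nabla e\|_\Omega^2\le C_r\Big(\sum_{K\in\cT_h}\eta_K^2+\eta_\Gamma^2\Big)
+\|\nabla\tilde e\|_\Omega^2,\qquad \tn e\tn\lesssim\eta .
\end{equation}
The constants depend only on $d$, $C_0$ and the shape regularity of $\cT_h$.
\end{thm}

\begin{proof}
We split the error as \citet{BHL22} do. By Theorem~\ref{thm:ext},
$e-\tilde e\in H_0^1(\Omega)$. Write $e=e_0+e_*$, where $e_0\in H_0^1(\Omega)$
and $(\nabla e_*,\nabla v)_\Omega=0$ for all $v\in H_0^1(\Omega)$. Then
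\[
\|\nabla e\|_\Omega^2=\|\nabla e_0\|_\Omega^2+\|\nabla e_*\|_\Omega^2,\qquad
\|\nabla e_*\|_\Omega\le\|\nabla\tilde e\|_\Omega .
\]
Expand $e_0=\sum\alpha_{j,z}\psi_{j,z}$ with
$\|\alpha\|_{\ell^2}\lesssim\|\nabla e_0\|_\Omega$. Since $e_0=Pe_0$,
\[
\|\nabla e_0\|_\Omega^2=\cR(e_0)
=\sum_{\cN_\Gamma}\alpha_{j,z}\cR(P\psi_{j,z})
+\sum_{\cN\setminus\cN_\Gamma}\alpha_{j,z}\cR(P\psi_{j,z}).
\]
The first sum is at most $\eta_\Gamma\|\alpha\|_{\ell^2}$. In the second, the
support of $\psi_{j,z}$ has distance at least $2^{-j}$ from $\Gamma$, so
$P\psi_{j,z}=\psi_{j,z}|_\Omega$. Let $y_j$ be the sum of the terms
$\alpha_{j,z}\psi_{j,z}\one_\Omega$ of level $j$ with $(j,z)\notin\cN_\Gamma$,
and let $y=y_0+\dots+y_n$. By \eqref{eq:bpx},
$\|\nabla y\|_\Omega\lesssim\|\alpha\|_{\ell^2}$. Since $y_j$ vanishes where
$\rho<2^{-j}$, the Cauchy--Schwarz inequality gives
$y^2\lesssim\rho^2\sum_j4^jy_j^2$, and hence
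\[
\|y/\rho\|_\Omega^2\lesssim\sum_j4^j\|y_j\|_\Omega^2
\lesssim\|\alpha\|_{\ell^2}^2 .
\]
Lemma~\ref{lem:res} below now bounds the second sum, as $n\to\infty$, by
$C(\sum_K\eta_K^2)^{1/2}\|\alpha\|_{\ell^2}$. This proves the first inequality.
The second follows because $|g-u_h|_\Gamma\le\|\nabla\tilde e\|_{\IR^d}$.
\end{proof}

\begin{lem}\label{lem:res}
If $y$ is Lipschitz on $\IR^d$ and vanishes outside $\Omega$, then
\[
|\cR(y)|\lesssim\Big(\sum_{K\in\cT_h}\eta_K^2\Big)^{1/2}
\big(\|\nabla y\|_\Omega+\|y/\rho\|_\Omega\big).
\]
\end{lem}

\begin{proof}
Call the vertices in \eqref{eq:galerkin} \emph{inner}. Put
$Iy=\sum_{x\ \mathrm{inner}}y_x\lambda_x$, where $y_x$ is the mean of $y$ over
the support of $\lambda_x$, and put $r=y-Iy$. An element $K$ with an inner
vertex lies in $\Omega$, and $\tilde h=h_K$ on it. If all vertices of $K$ are
inner, Poincar\'e's inequality gives
$h_K^{-1}\|r\|_K+\|\nabla r\|_K\lesssim\|\nabla y\|_{\triangle_K}$. For any
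other element that meets $\Omega$ we have $\rho\lesssim h_K$ on $\triangle_K$.
Then $\tilde h\simeq\rho$ on $K$, and
\[
h_K^{-1}\|Iy\|_K+\|\nabla Iy\|_K\lesssim h_K^{-1}\|y\|_{\triangle_K}
\lesssim\|y/\rho\|_{\triangle_K\cap\Omega}.
\]
Altogether,
$\|r/\tilde h\|_\Omega+\|\nabla r\|_\Omega
\lesssim\|\nabla y\|_\Omega+\|y/\rho\|_\Omega$.
On $K$ we have $|\nabla\tilde h|\le1$. The scaled $W^{1,1}(K)$ trace inequality,
applied to $r^2/\tilde h$ extended by zero outside $\Omega$, therefore gives
\[
\|\tilde h^{-1/2}r\|_{\partial K\cap\Omega}^2
\lesssim\|r/\tilde h\|_{K\cap\Omega}^2+\|\nabla r\|_K^2 .
\]
By \eqref{eq:galerkin}, $\cR(y)=\cR(r)$. Integration by parts on each element
and the Cauchy--Schwarz inequality finish the proof.
\end{proof}

\section{Efficiency}\label{sec:5}

Let $\operatorname{osc}_K=\|\tilde h(f-f_K)\|_{K\cap\Omega}$, where $f_K$ is the
polynomial of degree $k$ that minimizes this norm. Because of the weight
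$\tilde h$, the bubble function technique \citep{Ve13} applies to all elements,
however they are cut.

\begin{lem}\label{lem:loceff}
For every $K\in\cT_h$,
\[
\eta_K^2\lesssim\|\nabla e\|_{\triangle_K\cap\Omega}^2
+\sum_{K'\subset\triangle_K}\operatorname{osc}_{K'}^2 .
\]
\end{lem}

\begin{proof}
By Besicovitch's theorem we can cover $K\cap\Omega$ by balls $B_i$ of bounded
overlap, with centers $x_i\in K\cap\Omega$ and radii $r_i=\tilde h(x_i)/2$. Then
$B_i\subset\Omega$, and $\tilde h\simeq r_i$ on $B_i\cap\triangle_K$. A
homothety with center $x_i$ and ratio comparable to $r_i/h_K$ maps $K$ onto a
simplex $K_i\subset K\cap B_i$. The element bubble of $K_i$ gives
\[
r_i\|f_K+\Delta u_h\|_{K_i}\lesssim\|\nabla e\|_{K_i}+r_i\|f-f_K\|_{K_i}.
\]
The function on the left is a polynomial, so $K_i$ may be replaced there by
$K\cap B_i$. Squaring and summing bounds the first term of $\eta_K^2$.

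For a facet $F=K\cap K'$ we cover $F\cap\Omega$ in the same way, with centers on
$F$. The homothety now maps $K$, $K'$ and $F$ into themselves, and we choose its
ratio so that the images $K_i$, $K_i'$ and $F_i$ lie in $B_i$. The facet and
element bubbles on $K_i\cup K_i'$ give
\[
r_i^{1/2}\|\jump{\partial_nu_h}\|_{F_i}\lesssim\|\nabla e\|_{K_i\cup K_i'}
+r_i\|f-f_K\|_{K_i}+r_i\|f-f_{K'}\|_{K_i'} .
\]
As before we replace $F_i$ by $F\cap B_i$, square and sum.
\end{proof}

\begin{thm}\label{thm:eff}
For every open set $\Omega\subset(0,1)^d$,
\begin{equation}\label{eq:eff}
\eta_\Gamma\le C_e\|\nabla e\|_\Omega,\qquad
\|\nabla\tilde e\|_{\IR^d}\le C_e|g-u_h|_\Gamma ,
\end{equation}
where $C_e$ depends only on $d$. Consequently
\[
\tn e\tn^2\lesssim\eta^2\lesssim\tn e\tn^2
+\sum_{K\in\cT_h}\operatorname{osc}_K^2 ,
\]
with constants independent of $\Omega$ and of its position in the mesh.
\end{thm}

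\begin{proof}
For $\alpha\in\ell^2(\cN_\Gamma)$, the boundedness of $P$ and \eqref{eq:bpx}
give
\[
\sum\alpha_{j,z}\cR(P\psi_{j,z})
=\Big(\nabla e,\nabla P\sum\alpha_{j,z}\psi_{j,z}\Big)_\Omega
\lesssim\|\nabla e\|_\Omega\|\alpha\|_{\ell^2}.
\]
This is the first bound. Next let $W\in H^1_{\rm loc}(\IR^d)$ have trace
$g-u_h$, and let $m'$ be its mean over $[-1,2]^d$. Let $\chi$ be a fixed cutoff
function that is supported in this cube and equals one on $[0,1]^d$. By the
choice of $m$, Theorem~\ref{thm:ext} and Poincar\'e's inequality,
\[
\|\nabla\tilde e\|_{\IR^d}\le\|\nabla E(g-u_h-m')\|_{\IR^d}
\lesssim\|\chi(W-m')\|_{1,2}\lesssim\|\nabla W\|_{\IR^d}.
\]
This is the second bound. The last assertion follows from \eqref{eq:eff},
Lemma~\ref{lem:loceff} and Theorem~\ref{thm:rel}.
\end{proof}

If $\Omega$ has thin parts, $|g-u_h|_\Gamma$ may be much larger than
$\|\nabla e\|_\Omega$. The correction can then be improved at a rate that does
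not depend on the geometry. For $v\in H^1(\Omega)$ put
\[
\mathcal Cv=\sum_{\cN}(\nabla v,\nabla P\psi_{j,z})_\Omega\,P\psi_{j,z}.
\]

\begin{cor}\label{cor:iterate}
Let $\tilde e_0=\tilde e|_\Omega$ and
$\tilde e_{i+1}=\tilde e_i-\tau_i\mathcal C\tilde e_i$, where $\tau_i\in\IR$
minimizes $\|\nabla\tilde e_{i+1}\|_\Omega$. The first inequality in
\eqref{eq:rel} holds with every $\tilde e_i$ in place of $\tilde e$, and
\[
\|\nabla\tilde e_i\|_\Omega^2\le\|\nabla e\|_\Omega^2
+C_e^2\,q^{2i}\,|g-u_h|_\Gamma^2 ,
\]
where $q<1$ depends only on $d$.
\end{cor}

\begin{proof}
As in the proofs of Theorems~\ref{thm:rel} and~\ref{thm:eff}, \eqref{eq:bpx} and
the properties of $P$ give
\begin{equation}\label{eq:frame}
\sum_{\cN}(\nabla v,\nabla P\psi_{j,z})_\Omega^2\simeq\|\nabla v\|_\Omega^2
\qquad\text{for }v\in H_0^1(\Omega).
\end{equation}
So $\mathcal C$ is self-adjoint on $H_0^1(\Omega)$, with spectrum in a compact
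subinterval of $(0,\infty)$ that depends only on $d$. Write
$\tilde e_i=e_*+y_i$, with $e_*$ as above. Then $y_i\in H_0^1(\Omega)$, which is
all that the proof of the first inequality in \eqref{eq:rel} requires. Moreover
$\mathcal C\tilde e_i=\mathcal Cy_i$ and
$\|\nabla\tilde e_i\|_\Omega^2=\|\nabla e_*\|_\Omega^2+\|\nabla y_i\|_\Omega^2$.
A suitable fixed step length reduces $\|\nabla y_i\|_\Omega$ by a factor
$q(d)<1$, and the optimal one does at least as well. It remains to use
$\|\nabla e_*\|_\Omega\le\|\nabla e\|_\Omega$ and \eqref{eq:eff}.
\end{proof}

\section{Computation and Examples}\label{sec:6}

\subsection{Computation of the Estimator}

For a general open set, $\tilde e$ and $\eta_\Gamma$ involve all levels. For a
geometry given on a grid, such as a voxel image, the finite algorithm suffices.

Let $S$ be any finite set of nodes of level $n$. Take the leaves
$L_z=z+[0,2^{-n}]^d$, $z\in S$, and let $N_S$ be the number of active cubes. For
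$W\in V_n$ run the two sweeps with $a_{L_z}=W(z)$, and then reset the values of
$v_n$ on $S$ to those of $W$. The result $E_SW\in V_n$ depends only on $W|_S$.

\begin{thm}\label{thm:discrete}
\begin{itemize}
\item[(a)] $\|E_SW\|_{1,p}\le C(d,p)\|W\|_{1,p}$ for all $W\in V_n$. The
function $E_SW$, and for $p=2$ its energy, are computed in $O(N_S)$ arithmetic
operations.
\item[(b)] Let $p=2$, and let $S\subset[0,1]^d$ contain all nodes on the
boundary of the unit cube. Consider the Laplacian on the finite element
functions of level $n$ on this cube that vanish on $S$, and let $P_S=I-E_S$,
restricted to the cube. The preconditioner
\[
r\mapsto\sum_{(j,z)\in\cN,\ j\le n}r(P_S\psi_{j,z})\,P_S\psi_{j,z}
\]
gives a condition number at most $C(d)$, and it is applied in $O(2^{nd})$
operations.
\item[(c)] Let $p=2$. Suppose that $\Gamma=\partial\Omega$ is a union of closed
facets of cubes in $\cD_n$, and that $g-u_h$ is multilinear on each of them. Let
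$S$ be the set of nodes on $\Gamma$. Then Theorems~\ref{thm:rel}
and~\ref{thm:eff} hold with $E_S$ and its sets $U_j$ in place of $E$, and with
$\cN_\Gamma$ restricted to $j\le n$.
\end{itemize}
\end{thm}

\begin{proof}
(a) Lemma~\ref{lem:finite} bounds $v_n$. For $z\in S$ the value $v_n(z)$ is an
average of nearby nodal values of $W$, so the reset changes it by at most
$C2^{-n}\Lambda_{L_z}$. The change and its gradient are therefore bounded
pointwise by $C\,MG$. The sweeps take a bounded number of operations per active
cube, since $v_j$ on $3Q$ requires $v_{j-1}$ only on $3\hQ$. By
\eqref{eq:frozen}, the support of $E_SW$ is covered by $O(N_S)$ nonoverlapping
cubes on which this function is multilinear and known.

(b) This is the fictitious space argument of \citet{Ne91}. By (a), $P_S$ is a
uniformly bounded projection of $V_n\cap H_0^1((0,1)^d)$ onto the space in
question. With \eqref{eq:bpx} for $j\le n$ we obtain the analogue of
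\eqref{eq:frame}, which is the bound on the condition number. The preconditioner
is $P_S\mathcal BP_S^T$, where $\mathcal B$ is that of \citet{BPX90} on the full
cube. The transpose is applied by reversing the sweeps, at the same cost.

(c) A function in $V_n$ is determined on $\Gamma$ by its values on $S$. Hence
$\tilde e$ has the correct trace, and $W\mapsto(W-E_SW)|_\Omega$ maps $V_n$ to
$H_0^1(\Omega)$. Let $I_n$ be the interpolant of \citet{SZ90} onto $V_n$, with
the averaging facets chosen in $\Gamma$ for the nodes of $S$, and in the
boundary of the unit cube for the other nodes on that boundary. It is
$H^1$-stable and preserves piecewise multilinear traces on $\Gamma$. The proof
of Theorem~\ref{thm:eff} therefore applies, with (a) used for
$I_n(\chi(W-m'))$.

For reliability it suffices to bound $\cR(v)$ for $v\in C_c^\infty(\Omega)$. The
function $I_nv$ vanishes on $S$, so $E_SI_nv=0$. Since the leaves cover
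$\Gamma$, the term $\cR(I_nv)$ is bounded as in the proof of
Theorem~\ref{thm:rel}, with levels $j\le n$. The remainder
$y=(v-I_nv)\one_\Omega$ satisfies
$2^n\|y\|_\Omega+\|\nabla y\|_\Omega\lesssim\|\nabla v\|_\Omega$. A facet
$\Sigma\subset\Gamma$ is uniformly fat at scales below $2^{-n}$, so Hardy's
inequality \citep{Le88} and scaling give
\[
\|y/\operatorname{dist}(\cdot,\Sigma)\|_{\Sigma_1}
\lesssim\|\nabla y\|_{\Sigma_2}+2^n\|y\|_{\Sigma_2},
\]
where $\Sigma_t$ is the neighborhood of $\Sigma$ of width $t2^{-n}$. Summing the
squares over the facets, and using $\rho\ge2^{-n}$ elsewhere, we get
$\|y/\rho\|_\Omega\lesssim\|\nabla v\|_\Omega$. Lemma~\ref{lem:res} then bounds
$\cR(y)$.
\end{proof}

The level $n$ in (c) may be much finer than the mesh $\cT_h$. Only the $N_S$
cubes along the boundary enter the sweeps, and $\eta_\Gamma^2$ has $O(N_S)$
terms.

\subsection{Examples}

The following examples are analytic; we report no numerical experiments. In all
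of them $p=2$.

\begin{example}
Consider an active cube $i$ levels above the leaves. If the leaves fill a layer
along a coordinate hyperplane, then $\sigma_Q=2\theta_{Q'}$ and
$\theta_Q\ge1/2$. All cubes are thick, and the algorithm is an extension by
local averages, as in Whitney's construction. For a single leaf in $d=2$, or a
row of leaves in $d=3$, we get $\theta_Q=1/(1+i)$. For a single leaf in $d=3$ we
get $\theta_Q=1/(2^{i+1}-1)$. Up to constants these are the relative capacities
of a small disc, a thin wire and a small ball.
\end{example}

\begin{example}
Let $\Omega=(0,1)^2\setminus L$, where $L\in\cD_n$, $n\ge2$, contains the center
of the square. Let $f=0$, and let $g=1$ on $\partial L$ and $g=0$ on the outer
boundary. A discretization that overlooks the hole returns $u_h=0$. All
residuals vanish, while $\|\nabla e\|_\Omega^2=|g|_\Gamma^2\simeq1/n$. The term
$h^{-1}\|g-u_h\|_{\partial\Omega}^2=2^{2-n}/h$ is exponentially too small. A
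lifting that decreases linearly with the distance from the hole has energy
$\gtrsim1$ whatever its width, and is too large by a factor of at least order
$n$. By Theorems~\ref{thm:rel} and~\ref{thm:eff}, the correction
\eqref{eq:etilde} has energy $\simeq1/n$. So does its finite version, which
takes $O(n)$ operations.
\end{example}

\begin{example}
Let $\Omega$ be the open unit square with the vertices of a mesh of size $h$
removed, and let $f=1$, $g=0$ and $u_h=0$. Then \eqref{eq:galerkin} is void,
$\tilde e=0$ and $\sum_K\eta_K^2\le h^2$. Points have no capacity, so $u$ is the
solution on the full square and $\|\nabla e\|_\Omega\simeq1$. Hence
$\eta_\Gamma$ cannot be omitted from Theorem~\ref{thm:rel}.
\end{example}

\begin{thebibliography}{99}\small

\bibitem[Adams and Hedberg(1996)]{AH96}
D.~R. Adams and L.~I. Hedberg, \emph{Function Spaces and Potential Theory},
Springer, 1996.

\bibitem[Arcozzi et~al.(2014)]{ARSW14}
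N.~Arcozzi, R.~Rochberg, E.~T. Sawyer and B.~D. Wick, Potential theory on trees,
graphs and Ahlfors-regular metric spaces, \emph{Potential Anal.} 41 (2014),
317--366.

\bibitem[Benjamini and Peres(1992)]{BP92}
I.~Benjamini and Y.~Peres, Random walks on a tree and capacity in the interval,
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 28 (1992), 557--592.

\bibitem[Bramble et~al.(1990)]{BPX90}
J.~H. Bramble, J.~E. Pasciak and J.~Xu, Parallel multilevel preconditioners,
\emph{Math. Comp.} 55 (1990), 1--22.

\bibitem[Buffa et~al.(2022)]{BCV22}
A.~Buffa, O.~Chanon and R.~V\'azquez, Analysis-aware defeaturing: problem
setting and a posteriori estimation, \emph{Math. Models Methods Appl. Sci.} 32
(2022), 359--402.

\bibitem[Burman and Hansbo(2012)]{BH12}
E.~Burman and P.~Hansbo, Fictitious domain finite element methods using cut
elements: II. A stabilized Nitsche method, \emph{Appl. Numer. Math.} 62 (2012),
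328--341.

\bibitem[Burman et~al.(2022)Burman, He and Larson]{BHL22}
E.~Burman, C.~He and M.~G. Larson, A posteriori error estimates with boundary
correction for a cut finite element method, \emph{IMA J. Numer. Anal.} 42
(2022), 333--362; arXiv:1906.00879.

\bibitem[Capatina and He(2021)]{CH21}
D.~Capatina and C.~He, Flux recovery for cut finite element method and its
application in a posteriori error estimation, arXiv:2106.02547, 2021.

\bibitem[Carstensen and Sauter(2004)]{CS04}
C.~Carstensen and S.~A. Sauter, A posteriori error analysis for elliptic PDEs on
domains with complicated structures, \emph{Numer. Math.} 96 (2004), 691--721.

\bibitem[Chen et~al.(2021)]{CLX21}
Z.~Chen, K.~Li and X.~Xiang, An adaptive high-order unfitted finite element
method for elliptic interface problems, \emph{Numer. Math.} 149 (2021),
507--548.

\bibitem[Dahmen and Kunoth(1992)]{DK92}
W.~Dahmen and A.~Kunoth, Multilevel preconditioning, \emph{Numer. Math.} 63
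(1992), 315--344.

\bibitem[D\"orfler and Rumpf(1998)]{DR98}
W.~D\"orfler and M.~Rumpf, An adaptive strategy for elliptic problems including
a posteriori controlled boundary approximation, \emph{Math. Comp.} 67 (1998),
1361--1382.

\bibitem[Fefferman et~al.(2014)]{FIL14}
C.~Fefferman, A.~Israel and G.~K. Luli, Sobolev extension by linear operators,
\emph{J. Amer. Math. Soc.} 27 (2014), 69--145.

\bibitem[Fefferman and Klartag(2023)]{FK23}
C.~Fefferman and B.~Klartag, Linear extension operators for Sobolev spaces on
radially symmetric binary trees, \emph{Adv. Nonlinear Stud.} 23 (2023).

\bibitem[Haase et~al.(1994)]{HLMN94}
G.~Haase, U.~Langer, A.~Meyer and S.~V. Nepomnyaschikh, Hierarchical extension
operators and local multigrid methods in domain decomposition preconditioners,
\emph{East-West J. Numer. Math.} 2 (1994), 173--193.

\bibitem[Hedberg and Wolff(1983)]{HW83}
L.~I. Hedberg and T.~H. Wolff, Thin sets in nonlinear potential theory,
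\emph{Ann. Inst. Fourier} 33 (1983), 161--187.

\bibitem[Jonsson and Wallin(1984)]{JW84}
A.~Jonsson and H.~Wallin, \emph{Function Spaces on Subsets of $\IR^n$}, Harwood,
1984.

\bibitem[Kornhuber and Yserentant(1994)]{KY94}
R.~Kornhuber and H.~Yserentant, Multilevel methods for elliptic problems on
domains not resolved by the coarse grid, \emph{Contemp. Math.} 180 (1994),
49--60.

\bibitem[Larson et~al.(2026)]{LLM26}
M.~G. Larson, K.~Larsson and S.~Mahata, Error estimates for Nitsche's method on
approximate domains, arXiv:2604.00861, 2026.

\bibitem[Lewis(1988)]{Le88}
J.~L. Lewis, Uniformly fat sets, \emph{Trans. Amer. Math. Soc.} 308 (1988),
177--196.

\bibitem[Nepomnyaschikh(1991)]{Ne91}
S.~V. Nepomnyaschikh, Mesh theorems on traces, normalizations of function traces
and their inversion, \emph{Soviet J. Numer. Anal. Math. Modelling} 6 (1991),
223--242.

\bibitem[Oswald(1994)]{Os94}
P.~Oswald, \emph{Multilevel Finite Element Approximation}, Teubner, 1994.

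\bibitem[Repin et~al.(2003)]{RSS03}
S.~Repin, S.~Sauter and A.~Smolianski, A posteriori error estimation for the
Dirichlet problem with account of the error in the approximation of boundary
conditions, \emph{Computing} 70 (2003), 205--233.

\bibitem[Rychkov(2000)]{Ry00}
V.~S. Rychkov, Linear extension operators for restrictions of function spaces to
irregular open sets, \emph{Studia Math.} 140 (2000), 141--162.

\bibitem[Scott and Zhang(1990)]{SZ90}
L.~R. Scott and S.~Zhang, Finite element interpolation of nonsmooth functions
satisfying boundary conditions, \emph{Math. Comp.} 54 (1990), 483--493.

\bibitem[Shvartsman(2009)]{Sh09}
P.~Shvartsman, Sobolev $W^1_p$-spaces on closed subsets of $\IR^n$,
\emph{Adv. Math.} 220 (2009), 1842--1922.

\bibitem[Tyulenev(2021)]{Ty21}
A.~I. Tyulenev, Almost sharp descriptions of traces of Sobolev
$W^1_p(\IR^n)$-spaces to arbitrary compact subsets of $\IR^n$. The case
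$p\in(1,n]$, arXiv preprint, 2021.

\bibitem[Verf\"urth(2013)]{Ve13}
R.~Verf\"urth, \emph{A Posteriori Error Estimation Techniques for Finite Element
Methods}, Oxford University Press, 2013.

\bibitem[Vodop'yanov and Tyulenev(2020)]{VT20}
S.~K. Vodop'yanov and A.~I. Tyulenev, Sobolev $W^1_p$-spaces on $d$-thick closed
subsets of $\IR^n$, \emph{Sb. Math.} 211 (2020), 786--837.

\bibitem[Whitney(1934)]{Wh34}
H.~Whitney, Analytic extensions of differentiable functions defined in closed
sets, \emph{Trans. Amer. Math. Soc.} 36 (1934), 63--89.

\end{thebibliography}
\end{document}
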